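\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\Zid}{Z^{\mathrm{id}}}
\newcommand{\wick}[1]{{:}\,|#1|^4{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}

\title{The $\varphi^4_2$ limit of the dilute Bose gas in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the complex $\varphi^4_2$ field theory from the two-dimensional Bose gas near its critical temperature. The interaction is any repulsive radial potential of finite range, hard discs included. On a torus of the size of the correlation length, we prove convergence of the partition function and of all reduced density matrices. In the thermodynamic limit, we prove the universal equation of state predicted by Prokof'ev and Svistunov. The proof compares the quantum gas with a Cox process, which is then treated by the particle version of Nelson's argument due to Delgadino and Gvalani.
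\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The goal of this paper is to prove that a dilute gas of bosons in two dimensions is governed, near its critical temperature, by the $\varphi^4_2$ Euclidean field theory. On the bosonic Fock space over the torus $\Lambda=\Lambda_L=\R^2/L\mathbb Z^2$, consider
\[
H=\bigoplus_{n\ge0}\Big(\sum_{i=1}^n-\Delta_i+\sum_{i<j}v(x_i-x_j)\Big).
\]
Here $v:\R^2\to[0,\infty]$ is measurable, radial and compactly supported, with scattering length $a>0$. The operator is defined by its quadratic form, and traces are taken over the closure of the form domain. With $\cN$ the number operator, the pressure and the dimensionless coupling are
\[
p(\beta,\mu)=\limsup_{L\to\infty}\frac{1}{\beta L^2}\log\Tr e^{-\beta(H-\mu\cN)},\qquad \gamma=\frac{8\pi}{\log(\beta/a^2)}.
\]

For small $\gamma$, a Berezinskii--Kosterlitz--Thouless transition is expected at $\beta\mu\approx\frac{\gamma}{2\pi}\log\frac1\gamma$ \cite{FH,PRS}. Mean-field theory fails in a window of width $\gamma$ around this value, called the fluctuation region. Prokof'ev and Svistunov \cite{PS} predicted that the equation of state in this window is a universal function, given by the classical $|\varphi|^4$ model. This universality has been observed in cold atoms \cite{Hung}.

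On the rigorous side, Lieb and Yngvason \cite{LY} found the ground state energy. Deuchert, Mayer and Seiringer \cite{DMS,MS} found the leading interaction correction to the free energy. In the fluctuation region their result corresponds to the term $\log^2\gamma$ below, and its error is much larger than the predicted universal term. We prove the prediction.

\begin{theorem}\label{thm:intro}
Fix $v$ and $X\in\R$, and let $\beta\mu=\gamma\big(\frac1{2\pi}\log\frac1\gamma+X\big)$. Then, as $\beta\to\infty$,
\[
\beta^2p(\beta,\mu)=\frac{\pi}{24}+\gamma\Big(\frac{\log^2\gamma}{16\pi^2}+\frac{X}{4\pi}\log\frac1\gamma+\Pi(X)+o(1)\Big).
\]
The convex function $\Pi$ does not depend on $v$. If $m>0$ solves $X=-m-\frac{1}{2\pi}\log m$, then
\[
\Pi(X)=\mathsf p(1,m)+\frac{\log^2m}{16\pi^2}+\frac{m(\log m-1)}{4\pi},
\]
where $\mathsf p$ is the pressure of the complex $\varphi^4_2$ theory (see Theorem~\ref{thm:pressure}). Wherever $\Pi$ is differentiable, both one-sided derivatives $\rho=\partial_\mu^\pm p$ satisfy
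\[
\beta\rho=\frac1{4\pi}\log\frac1\gamma+\Pi'(X)+o(1).
\]
\end{theorem}

We do not prove that the transition occurs.

\subsection{Classical field limits}
Nonlinear Gibbs measures were derived from quantum gases by Lewin, Nam and Rougerie \cite{LNR} and by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS1}. These works treat a weak potential of fixed range at an inverse temperature $\lambda\to0$, and the limit has a nonlocal interaction.

The closest result to ours is \cite{FKSS2}. It obtains the local $\varphi^4_2$ theory by letting the range shrink, more slowly than any power of $\lambda$. Jougla and Rougerie \cite{JR} allow the range to be a small power of $\lambda$, as do Nam, Zhu and Zhu \cite{NZZ} for $\varphi^4_3$.

All of these results concern a finite box and a dense gas, in which each particle interacts weakly with many others. In two dimensions the gas is dilute only when the range is below the interparticle distance, which is $\sqrt\lambda$ up to a logarithm. We know of no earlier derivation in that regime. Theorem~\ref{thm:main} gives one for every range below $\lambda^{1/2+\eta}$, with no regularity or positive definiteness of the potential.

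\subsection{Method of proof}
The ideal Bose gas is a Gaussian mixture of coherent states. Its particle positions therefore form a Cox process: given a Gaussian field $\varphi$, they are Poisson with intensity $|\varphi|^2/\lambda$ \cite{Macchi}. Let $\mathcal K$ be the free Hamiltonian times $\lambda$, and let $\mathcal W$ be a bounded function of the positions. Then
\begin{equation}\label{eq:sandwich}
\E\,e^{-\E[\mathcal W\mid\varphi]}\le\frac{\Tr e^{-\mathcal K-\mathcal W}}{\Tr e^{-\mathcal K}}\le\E\,e^{-\mathcal W}.
\end{equation}
The first inequality follows from monotonicity of relative entropy, in the spirit of the Berezin--Lieb inequalities used in \cite{LNR}. The second is the Golden--Thompson inequality. The two sides agree asymptotically when the Poisson fluctuations of $\mathcal W$ are negligible.

This fails for hard discs, so we first soften the potential. On the left we insert a Jastrow factor. On the right we use a variant of Dyson's lemma with separation of high momenta, due to Lieb, Seiringer and Solovej \cite{LSS} and also used in \cite{DMS}. The thermodynamic limit uses conditioning as in \cite{GRS}, and Robinson's change of boundary conditions \cite{Rob}.

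\subsection{Nelson's argument for particles}
The right side of \eqref{eq:sandwich} is the exponential moment of a renormalised pair energy of conditionally independent points. Delgadino and Gvalani \cite{DG} bounded such a moment for the logarithmic gas by carrying Nelson's argument \cite{Nelson} from fields to particles; see \cite{DGR,WZ} for Riesz gases. Their scheme has three ingredients:
\begin{enumerate}
\item a pointwise lower bound on the energy, which diverges but is needed only on rare events;
\item a regularised energy with a milder lower bound;
\item a comparison of the two, in which independence of the particles replaces hypercontractivity.
\end{enumerate}

We follow this scheme. The pointwise bound is Lemma~\ref{lem:soft}(a). The regularised energy is the Wick-ordered quartic energy of $\varphi$, and the comparison is Lemma~\ref{lem:cell}. Two features differ from \cite{DG}. Our base measure $|\varphi|^2$ is random and unbounded. Our pointwise bound is a small power of $1/\lambda$ instead of a logarithm, so finitely many moments do not suffice. We therefore estimate conditional Laplace transforms, one cell at a time. The errors are then proportional to the volume, which makes the thermodynamic limit accessible.

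\section{Assumptions and main results}
We choose units in which the correlation length is of order one, and write $\lambda$ for the inverse temperature. Fix $g,m>0$ and $\eta\in(0,\frac14]$. Constants $c,C>0$ depend only on these numbers unless stated otherwise. Throughout, $\lambda$ is sufficiently small and $L\ge1$.

For $R$ larger than the range of $v$, the scattering length is defined by
\begin{equation}\label{eq:scat}
e(R):=\min\Big\{\int_{B_R}|\nabla f|^2+\tfrac12v|f|^2:\ f=1\text{ on }\partial B_R\Big\}=\frac{2\pi}{\log(R/a)},
\end{equation}
see \cite[Appendix C]{LSSY}.

\begin{assumption}\label{ass}
The radial potential $v=v_\lambda:\R^2\to[0,\infty]$ satisfies:
\begin{enumerate}
\item Diluteness: $v(x)=0$ for $|x|>\lambda^{1/2+\eta}$.
\item Critical coupling: $\big|\log\frac1a-\frac{4\pi}{g\lambda}\big|\le\lambda^{-1/2}$.
\end{enumerate}
\end{assumption}

\begin{remark}
The assumption gives
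\begin{equation}\label{eq:e}
e(R)=\tfrac12g\lambda\,(1+O(\lambda^{1/2}))\qquad\text{for }2\lambda^{1/2+\eta}\le R\le1.
\end{equation}
It holds for hard discs of diameter $e^{-4\pi/(g\lambda)}$. It also holds for every fixed potential after a change of units, as shown at the end of Section~\ref{sec:pressure}.
\end{remark}

Let $h=-\Delta+m$ and
\[
Z=\Tr e^{-\lambda(H-\mu\cN)},\qquad \Gamma=Z^{-1}e^{-\lambda(H-\mu\cN)},\qquad \Zid=\Tr e^{-\lambda\dG(h)}.
\]
The reduced density matrices are $\Gamma^{(k)}=\sum_n\frac{n!}{(n-k)!}\Tr_{k+1,\dots,n}\Gamma|_{\cN=n}$. We write $P_\varphi$ for the projection onto the coherent state
\[
e^{-\|u\|_2^2/2}\bigoplus_n\frac{u^{\otimes n}}{\sqrt{n!}},\qquad u=\frac{\varphi}{\sqrt\lambda}.
\]

All Gaussian fields are complex, centred and invariant under a constant change of phase. Let $\varphi_\lambda$ be the field whose covariance is the Fourier multiplier
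\[
c_\lambda(p)=\frac{\lambda}{e^{\lambda(|p|^2+m)}-1},\qquad c_0(p)=\frac1{|p|^2+m}.
\]
The function $c_\lambda$ decreases in $\lambda$, and $e^{-\lambda(|p|^2+m)}c_0\le c_\lambda\le e^{-\lambda|p|^2/2}c_0$.

Put $\sigma=\sigma_L=\E|\varphi_\lambda(x)|^2$. By Poisson summation, $\sigma_L$ and $L^{-2}\log\Zid$ are at least their limits as $L\to\infty$. These limits are
\[
\sigma_\infty=-\frac1{4\pi}\log(1-e^{-\lambda m})\qquad\text{and}\qquad\frac{\Li_2(e^{-\lambda m})}{4\pi\lambda}.
\]
Moreover $\sigma_L-\sigma_\infty\le Ce^{-cL}$, so $\sigma\asymp\log(1/\lambda)$.

For a field $\varphi$ of variance $s$ we set $\frac g2\wick{\varphi}=U_s(\varphi)$, where
\begin{equation}\label{eq:U}
U_s(z)=\tfrac g2\big(|z|^4-4s|z|^2+2s^2\big)\ge-gs^2,\qquad |z|^4\le\tfrac4gU_s(z)+12s^2.
\end{equation}
Define
\[
V_\lambda=\int_\Lambda U_\sigma(\varphi_\lambda),\qquad z_\lambda=\E e^{-V_\lambda}\ge1,
\]
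and let $\nu_\lambda$ be the law of $\varphi_\lambda$ tilted by $e^{-V_\lambda}/z_\lambda$. By Lemma~\ref{lem:nelson}, these objects have limits $V_0,z_0,\nu_0$. The measure $\nu_0$ is the complex $\varphi^4_2$ measure on $\Lambda$.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, fix $L$, and let $|\mu-(2g\sigma_L-m)|\le\lambda^{1/2}$. Then, for every $k\ge1$,
\begin{align}
\big|\log(Z/\Zid)-g\sigma_L^2L^2-\log z_0\big|&\le C_L\lambda^{\eta/20},\label{eq:main1}\\
\Big\|\Gamma-\int P_\varphi\,d\nu_\lambda\Big\|_{1}&\le C_L\lambda^{\eta/20},\label{eq:main2}\\
\Big\|\lambda^k\Gamma^{(k)}-\int|\varphi^{\otimes k}\rangle\langle\varphi^{\otimes k}|\,d\nu_0\Big\|_{\mathrm{HS}}&\le C_{k,L}\lambda^{\eta/20}.\label{eq:main3}
\end{align}
\end{theorem}

For large $\ell$ put $b=\ell^{1/5}$. Fix smooth functions $0\le\zeta_\ell\le1$ supported in $[b,\ell-b]^2$, equal to $1$ on $[2b,\ell-2b]^2$, and with $|\nabla\zeta_\ell|\le C/b$. With $\varphi_0$ the free field on $\R^2$, let
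\[
\mathsf p_\ell(g)=\frac1{\ell^2}\log\E\exp\Big(-\frac g2\int\zeta_\ell^4\,\wick{\varphi_0}\Big)\ge0.
\]

\begin{theorem}\label{thm:pressure}
The limit $\mathsf p(g,m)=\lim_{\ell\to\infty}\mathsf p_\ell(g)$ exists and is finite. Let Assumption~\ref{ass} hold and let $|\mu-(2g\sigma_\infty-m)|\le\lambda^{1/2}$. Then the upper and lower limits of $L^{-2}\log Z$ as $L\to\infty$ both equal
\[
\frac{\Li_2(e^{-\lambda m})}{4\pi\lambda}+g\sigma_\infty^2+\mathsf p(g,m)+o(1)\qquad\text{as }\lambda\to0.
\]
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}
Until the final proof of this section, constants do not depend on $L$. We allow any $\mu=2g\sigma-m+\kappa$ with $|\kappa|\le1$, and set
\[
\eps=\lambda^{\eta/8},\qquad\theta=\eps+\frac{|\kappa|}{\sigma},\qquad t=\lambda(\mu+m),\qquad M=\sigma^2\eps^{-2}.
\]
Note that $\eps\ge\lambda^{1/32}$ and $0<t\le C\lambda\sigma$.

Tile $\Lambda$ by square \emph{cells} $Q$ of side $r\in[\eps\sqrt\lambda,2\eps\sqrt\lambda]$. Tile each cell by \emph{subcells} $q$ of side $r'\in[\eps^6\sqrt\lambda,2\eps^6\sqrt\lambda]$. Let $R=\eps^7\sqrt\lambda$, and let $n_S$ be the number of particles in a set $S$. On any square $S$, Sobolev's inequality gives
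\begin{equation}\label{eq:sob}
|S|\sup_S|u|^2\le C\int_S\big(|u|^2+|S|^2|\nabla^2u|^2\big).
\end{equation}

The first lemma softens the potential and gives the pointwise bound.

\begin{lemma}\label{lem:soft}
There are a constant $C_0$ and functions $\cU_Q\ge0$, each depending only on the particles in $Q$, such that
\[
\lambda H\ge\lambda\dG(T)+\sum_Q\cU_Q,\qquad T(p)=\begin{cases}(1-C_0\eps\lambda)|p|^2,&|p|\le1/r,\\ \eps|p|^2,&|p|>1/r.\end{cases}
\]
These functions satisfy
\begin{enumerate}
\item[(a)] $tn_Q-\cU_Q\le t$;
\item[(b)] $\cU_Q\ge\sum_{q\subset Q}u_q$, where
\[
u_q=(1-C_0\eps)\frac{g\lambda^2}{2\pi R^2}\,\mathbf 1_{n_q=2}\ \#\{(i,j):i\ne j,\ x_i\in B(x_j,R)\subset q\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=\sum_i\big(-\Delta_i+\frac12\sum_{j\ne i}v(x_i-x_j)\big)$. Fix $i$, freeze the other positions $Y$, and let $\psi$ be the wave function in the variable $x_i$. Split $\psi=\psi_<+\psi_>$ into frequencies $|p|\le1/r$ and $|p|>1/r$. The $i$-th term of the energy is $\|\nabla\psi_<\|_2^2+\mathcal E$, where
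\[
\mathcal E=\|\nabla\psi_>\|_2^2+\frac12\sum_{y\in Y}\int v(x-y)|\psi(x)|^2\,dx.
\]
By \eqref{eq:sob} and the frequency restriction, both the cells and the subcells satisfy
\begin{equation}\label{eq:band}
\sum_S|S|\sup_S|\nabla\psi_<|^2\le C\|\nabla\psi_<\|_2^2.
\end{equation}

Let $Y_1$ be the set of $y\in Y$ such that $y$ is the only point of $Y$ in its subcell and $B(y,R)$ lies in that subcell. These balls are disjoint. Apply Lemma~\ref{lem:ball} on each of them, with $\phi=\psi_<$ and $\tau=\eps$. Since $R/r'\le\eps$, \eqref{eq:band} gives
\begin{equation}\label{eq:fine}
\mathcal E\ge(1-C\eps)\frac{g\lambda}{2\pi R^2}\sum_{y\in Y_1}\int_{B(y,R)}|\psi|^2-C\eps\lambda\|\nabla\psi_<\|_2^2.
\end{equation}

Next choose one point $y\in Y$ in each cell that meets $Y$. The ball $B(y,2r)$ contains that cell, and these balls have bounded overlap. Lemma~\ref{lem:ball} with $\tau=1$ and \eqref{eq:band} give
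\begin{equation}\label{eq:crude}
\mathcal E\ge\frac{c\lambda}{r^2}\sum_{Q\cap Y\ne\emptyset}\int_Q|\psi|^2-C\lambda\|\nabla\psi_<\|_2^2.
\end{equation}

Add \eqref{eq:fine}, \eqref{eq:crude} and $\mathcal E\ge\|\nabla\psi_>\|_2^2$ with weights $1-2\eps$, $\eps$ and $\eps$. Integrate over $Y$, sum over $i$, and multiply by $\lambda$. Since $r^2\le4\eps^2\lambda$, we obtain the operator inequality with
\[
\cU_Q=\sum_{q\subset Q}u_q+c\,\eps^{-1}\lambda\,n_Q\mathbf 1_{n_Q\ge2}.
\]
This proves (b). Property (a) follows because $c\eps^{-1}\lambda\ge t$.
\end{proof}

We now compare the particle energy with the field energy. Call a field $\varphi$ \emph{regular} on $Q$ if $|\varphi|+\sqrt\lambda|\nabla\varphi|\le\eps^{-5}$ on $Q$. Given $s$ with $|s-\sigma|\le\eps$, define for $x\in Q$
\[
\widetilde U(x)=\begin{cases}U_s(\varphi(x))&\text{if $\varphi$ is regular on $Q$},\\-M&\text{otherwise.}\end{cases}
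\]
By \eqref{eq:U}, we have $-M\le\widetilde U\le U_s(\varphi)$.

\begin{lemma}\label{lem:cell}
Let $\varphi,\chi$ be smooth functions, and let the particles be Poisson with intensity $|\varphi+\chi|^2/\lambda$. There is a constant $C_1\ge1$ such that, for every cell $Q$,
\[
\log\E\,e^{tn_Q-\cU_Q}\le\int_Q\Big((g+C\theta)\sigma^2-(1-C_1\theta)\widetilde U+C\eps^{-22}\big(|\chi|^2+\lambda^2|\nabla^2\chi|^2\big)\Big).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:soft}(a), the left side is always at most $t\le C\sigma\eps^{-2}|Q|$. This proves the claim if $\varphi$ is not regular on $Q$.

Suppose that $\varphi$ is regular and $\sup_Q|\chi|>\eps$. Then $|\widetilde U|\le C\eps^{-20}$, while \eqref{eq:sob} gives
\[
\int_Q\big(|\chi|^2+\lambda^2|\nabla^2\chi|^2\big)\ge c\eps^2|Q|.
\]
So the claim holds in this case too.

Suppose finally that $\varphi$ is regular and $|\chi|\le\eps$ on $Q$, and put $\varphi'=\varphi+\chi$. We use Lemma~\ref{lem:soft}(b) and the independence of the subcells. Tilting by $e^{tn_q}$ gives
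\[
\E\,e^{tn_q-u_q}=\exp\Big(\frac{e^t-1}{\lambda}\int_q|\varphi'|^2\Big)\E'e^{-u_q},
\]
where $\E'$ refers to the Poisson intensity $\varrho=e^t|\varphi'|^2/\lambda$. Since $0\le u_q\le C\lambda\eps^{-14}\le\eps$, we have $\E'e^{-u_q}\le\exp(-(1-\eps)\E'u_q)$.

Regularity gives $\int_q\varrho\le C\eps^2$, and hence
\begin{align*}
\E'u_q&=(1-C_0\eps)\frac{g\lambda^2}{2\pi R^2}\,e^{-\int_q\varrho}\iint\mathbf 1_{x\in B(y,R)\subset q}\,\varrho(x)\varrho(y)\,dx\,dy\\
&\ge(1-C\eps)\frac g2\,|q|\min_q|\varphi'|^4.
\end{align*}
For $x,y\in q$ we have $|\varphi'(x)-\varphi(y)|\le4\eps$. Thus, at every point of $q$,
\[
\min_q|\varphi'|^4\ge|\varphi|^4-C\eps(|\varphi|^4+1),\qquad|\varphi'|^2\le|\varphi|^2+C\eps(|\varphi|^2+1).
\]
Also $(e^t-1)/\lambda\le2g\sigma+C\theta\sigma$. Summing over $q\subset Q$, we obtain
\[
\log\E\,e^{tn_Q-\cU_Q}\le\int_Q\Big(2g\sigma|\varphi|^2-\frac g2|\varphi|^4+C\theta\big(|\varphi|^4+\sigma^2\big)\Big).
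\]
The claim follows from \eqref{eq:U} and $|s-\sigma|\le\eps$.
\end{proof}

Call a real even multiplier $\hat K$ \emph{admissible} if
\begin{equation}\label{eq:adm}
|\hat K-\sqrt{c_\lambda}|\le\lambda\sqrt{c_\lambda}+\lambda^5(1+|p|)^{-6}.
\end{equation}
Let $\xi$ be complex white noise on $\Lambda$ and let $\varphi=\hat K(-i\nabla)\xi$. The variance $s$ of this field satisfies $|s-\sigma|\le C\lambda\sigma\le\eps$. We define $\widetilde U$ using this $\varphi$ and this $s$.

\begin{proposition}\label{prop:upper}
For every $L\ge1$ and every admissible $\hat K$,
\[
\log(Z/\Zid)\le(g+C\theta)\sigma^2|\Lambda|+\log\E\,e^{-\int_\Lambda\widetilde U}.
\]
\end{proposition}

\begin{proof}
Let $c'=\lambda/(e^{\lambda(T+m)}-1)$, $\varphi'=\sqrt{c'}(-i\nabla)\xi$ and $Z'=\Tr e^{-\lambda\dG(T+m)}$. The thermal state of each mode is a Gaussian mixture of coherent states, so
\begin{equation}\label{eq:Prep}
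e^{-\lambda\dG(T+m)}=Z'\,\E P_{\varphi'}.
\end{equation}
In the state $P_{\varphi'}$ the positions are Poisson with intensity $|\varphi'|^2/\lambda$. Lemma~\ref{lem:soft}, the min-max principle and the Golden--Thompson inequality in each sector therefore give
\begin{equation}\label{eq:GT}
Z\le Z'\,\E\prod_Q\E\big[e^{tn_Q-\cU_Q}\,\big|\,\varphi'\big].
\end{equation}

We next compare $c'$ with $c_\lambda$. For $|p|\le1/r$ we use the mean value theorem. For $|p|>1/r$ we have $\lambda T(p)\ge1/(4\eps)$, so $c'(p)\le\lambda^{10}(1+|p|)^{-12}$. Altogether,
\begin{equation}\label{eq:cc}
0\le c'-c_\lambda\le C\eps\lambda\,e^{-\lambda|p|^2/4}c_0+\lambda^{10}(1+|p|)^{-12}.
\end{equation}
The same bounds give
\[
\log(Z'/\Zid)\le\sum_p(|p|^2-T(p))c'(p)\le C\eps|\Lambda|.
\]

Apply Lemma~\ref{lem:cell} in \eqref{eq:GT} with $\chi=\varphi'-\varphi$. Then use H\"older's inequality with exponents $(1-C_1\theta)^{-1}$ and $(C_1\theta)^{-1}$. Since $\theta\ge\eps$, this yields
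\begin{align*}
\log(Z/\Zid)\le{}&(g+C\theta)\sigma^2|\Lambda|+(1-C_1\theta)\log\E\,e^{-\int\widetilde U}\\
&+\log\E\exp\Big(C\eps^{-23}\int_\Lambda\big(|\chi|^2+\lambda^2|\nabla^2\chi|^2\big)\Big).
\end{align*}
The factor $1-C_1\theta$ can be dropped. Indeed $\E\int\widetilde U\le\E\int U_s(\varphi)=0$, so the logarithm it multiplies is nonnegative.

The last expectation equals $\prod_p(1-y_p)^{-1}$, where
\[
y_p=C\eps^{-23}(1+\lambda^2|p|^4)(\sqrt{c'}-\hat K)^2.
\]
By \eqref{eq:adm} and \eqref{eq:cc}, we have $y_p\le C\eps^{-23}\lambda\le\frac12$ and $\sum_py_p\le C\eps^{-23}\lambda\sigma|\Lambda|\le\eps|\Lambda|$. This completes the proof.
\end{proof}

For the opposite bound, let $S$ denote the von Neumann entropy and $\cH(\cdot|\cdot)$ the relative entropy. We use monotonicity of $\cH$ and Pinsker's inequality $\|\Gamma'-\Gamma\|_1^2\le2\cH(\Gamma'|\Gamma)$; see \cite{OP}. Put $\Gamma_1=\int P_\varphi\,d\nu_\lambda$.

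\begin{proposition}\label{prop:lower}
If $1\le L\le\lambda^{-2}$, there is a state $\Gamma_2$ with $\|\Gamma_2-\Gamma_1\|_1\le\lambda$ and
\[
\log(Z/\Zid)\ge(g-C\theta)\sigma^2|\Lambda|+\log z_\lambda+\cH(\Gamma_2|\Gamma).
\]
\end{proposition}

\begin{proof}
Write $\nu=\nu_\lambda$ and $\mathcal K=\lambda\dG(h)$. As in \eqref{eq:Prep}, the ideal state is $\Gamma_0=e^{-\mathcal K}/\Zid=\E P_{\varphi_\lambda}$. Monotonicity of relative entropy under the map $\nu\mapsto\int P_\varphi\,d\nu$ gives
\begin{equation}\label{eq:dp}
0\le\cH(\Gamma_1|\Gamma_0)=\Tr\mathcal K\Gamma_1-S(\Gamma_1)+\log\Zid\le-\log z_\lambda-\E_\nu V_\lambda.
\end{equation}
Hence $\E_\nu V_\lambda\le0$, and \eqref{eq:U} yields $\E_\nu\int|\varphi|^4\le C\sigma^2|\Lambda|$.

The density of $\nu$ is at most $D=e^{g\sigma^2|\Lambda|}$, so $\Gamma_1\le D\Gamma_0$. Since $|\Lambda|\le\lambda^{-4}$, Lemma~\ref{lem:tail} also gives
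\begin{equation}\label{eq:C1}
\E_\nu\|\varphi\|_{C^1}^j\le\lambda^{-3j}\qquad(1\le j\le6).
\end{equation}

\emph{The Jastrow factor.} Let $f$ be the minimiser in \eqref{eq:scat} for the radius $\sqrt\lambda$, extended by $1$. Put $r_0=\lambda^{100}$ and $J=\min(1,f/f(r_0))$. By \eqref{eq:f}, we have $f(r_0)\ge1-C\lambda\sigma$ and $J=1$ outside $B_{r_0}$. Using also \eqref{eq:e},
\begin{equation}\label{eq:J}
\int\big(2|\nabla J|^2+vJ^2\big)\le g\lambda(1+C\lambda^{1/2}),\qquad\int|\nabla J|\le r_0.
\end{equation}
Let
\[
F=\prod_{i<j}J(x_i-x_j),\qquad\delta=1-\Tr F^2\Gamma_1,\qquad\Gamma_2=\frac{F\Gamma_1F}{1-\delta}.
\]
Since $1-F^2\le\sum_{i<j}\mathbf 1_{|x_i-x_j|\le r_0}$, \eqref{eq:C1} gives $\delta\le\lambda^{180}$. Since $(1-F)^2\le1-F^2$, we get $\|\Gamma_2-\Gamma_1\|_1\le C\sqrt\delta$.

\emph{Energy.} For any wave function $\Phi$,
\[
|\nabla_i(F\Phi)|\le|\nabla_i\Phi|+|\Phi|\sum_{j\ne i}|\nabla J(x_i-x_j)|.
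\]
Square this inequality, take $\Phi$ to be the coherent state, and sum over $i$. The diagonal terms and the potential combine into the pair potential $2|\nabla J|^2+vJ^2$. By \eqref{eq:J} and Young's inequality,
\begin{align*}
\Tr\big[\lambda(H+m\cN)FP_\varphi F\big]\le{}&\Tr\mathcal KP_\varphi+\frac g2(1+C\lambda^{1/2})\int|\varphi|^4\\
&+|\Lambda|\big(2\lambda^{-1}r_0\|\varphi\|_{C^1}^4+\lambda^{-2}r_0^2\|\varphi\|_\infty^6\big).
\end{align*}
Moreover
\[
\Tr\cN F^2\Gamma_1\ge\lambda^{-1}\E_\nu\int|\varphi|^2-\big(\delta\Tr\cN^2\Gamma_1\big)^{1/2}.
\]
By \eqref{eq:C1}, the terms containing $r_0$ or $\delta$ contribute $O(\lambda^{50})$, and so does the normalisation. Therefore
\begin{equation}\label{eq:energy}
\Tr\lambda(H-\mu\cN)\Gamma_2\le\Tr\mathcal K\Gamma_1+\E_\nu V_\lambda-(g-C\theta)\sigma^2|\Lambda|.
\end{equation}

\emph{Entropy.} Let $\pi_j$ and $\pi_j'$ be the decreasing eigenvalues of $\Gamma_1$ and $F\Gamma_1F$. The latter has the nonzero spectrum of $\Gamma_1^{1/2}F^2\Gamma_1^{1/2}\le\Gamma_1$. So $y_j=\pi_j-\pi_j'$ is nonnegative, and $\sum y_j=\delta$. From $\Gamma_1\le D\Gamma_0$ we get
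\[
\log\sum_jy_j^{1/2}\le\log\big(D^{1/2}\Tr\Gamma_0^{1/2}\big)\le\lambda^{-6}.
\]
Subadditivity of $-y\log y$ and Jensen's inequality now give
\[
S(\Gamma_1)-S(\Gamma_2)\le\delta-\sum_jy_j\log y_j\le\delta+2\delta\log\Big(\frac1\delta\sum_jy_j^{1/2}\Big)\le\lambda^{50}.
\]
Insert this bound, \eqref{eq:dp} and \eqref{eq:energy} into the identity
\[
\Tr\lambda(H-\mu\cN)\Gamma_2-S(\Gamma_2)=\cH(\Gamma_2|\Gamma)-\log Z
\]
to conclude.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Constants may now depend on $L$. Take $\hat K=\sqrt{c_\lambda}$ in Proposition~\ref{prop:upper}. If $\varphi$ is regular on every cell, then $\int\widetilde U=V_\lambda$. Otherwise we use $\widetilde U\ge-M$ and Lemma~\ref{lem:tail}. This gives
\[
\E\,e^{-\int\widetilde U}\le z_\lambda+C\lambda^{-1}\exp\big(ML^2-c\eps^{-10}/\sigma\big)\le z_\lambda+\lambda.
\]
Combining with Proposition~\ref{prop:lower}, we find for $|\kappa|\le1$
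\begin{equation}\label{eq:both}
\big|\log(Z/\Zid)-g\sigma^2L^2-\log z_\lambda\big|+\cH(\Gamma_2|\Gamma)\le C(\eps\sigma^2+|\kappa|\sigma).
\end{equation}
For $|\kappa|\le\lambda^{1/2}$, Lemma~\ref{lem:nelson} gives \eqref{eq:main1}. Pinsker's inequality gives $\|\Gamma-\Gamma_1\|_1\le C\sqrt\eps\,\sigma$, which implies \eqref{eq:main2}.

We turn to \eqref{eq:main3}. Applying \eqref{eq:both} at $\kappa$ and at $\kappa+\frac12$ gives $\Tr e^{\lambda\cN/2}\Gamma\le e^{C\sigma}$. By \eqref{eq:U}, we have $|z|^2\le C\sigma^{-1}U_\sigma(z)+C\sigma$. Jensen's inequality then gives
\[
\Tr e^{\lambda\cN/2}\Gamma_1\le\E_{\nu_\lambda}e^{\int|\varphi|^2}\le e^{C\sigma}.
\]
Separating the sectors $\lambda\cN\le\sigma^2$ and $\lambda\cN>\sigma^2$, we obtain
\[
\lambda^k\|\Gamma^{(k)}-\Gamma_1^{(k)}\|_1\le\sigma^{2k}\|\Gamma-\Gamma_1\|_1+C_ke^{C\sigma-\sigma^2/4}\le C_k\lambda^{\eta/20}.
\]
Moreover $\lambda^k\Gamma_1^{(k)}=\int|\varphi^{\otimes k}\rangle\langle\varphi^{\otimes k}|\,d\nu_\lambda$.

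It remains to replace $\nu_\lambda$ by $\nu_0$. Couple the fields as in Lemma~\ref{lem:nelson}. For an operator $A$ with smooth kernel, let $Y_\lambda=\langle\varphi_\lambda^{\otimes k},A\varphi_\lambda^{\otimes k}\rangle$. By Wick's theorem, $\E|Y_\lambda|^2$ is a finite sum of terms. Each term pairs $A\otimes\bar A$ with a product of $2k$ covariance kernels in disjoint variables. These kernels are bounded in $L^2(\Lambda^2)$, so $\E|Y_\lambda|^2\le C_k\|A\|_{\mathrm{HS}}^2$.

Now expand $Y_0-Y_\lambda$ telescopically. Each nonzero pairing contains the kernel of $c_0-c_\lambda$, whose norm is $O(\lambda^{1/2})$. Thus $\E|Y_0-Y_\lambda|^2\le C_k\lambda^{1/2}\|A\|_{\mathrm{HS}}^2$. By Lemma~\ref{lem:nelson} and the Cauchy--Schwarz inequality,
\[
\big|z_\lambda^{-1}\E Y_\lambda e^{-V_\lambda}-z_0^{-1}\E Y_0e^{-V_0}\big|\le C_k\lambda^{1/4}\|A\|_{\mathrm{HS}}.
\]
This proves \eqref{eq:main3}.
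\end{proof}

\section{Application to the equation of state}\label{sec:pressure}
\begin{proof}[Proof of Theorem \ref{thm:pressure}]
Let $\overline P_\lambda$ and $\underline P_\lambda$ be the upper and lower limits, as $L\to\infty$, of
\[
\frac{\log Z}{L^2}-\frac{\Li_2(e^{-\lambda m})}{4\pi\lambda}-g\sigma_\infty^2.
\]
Given $\ell$, we place $\lfloor L/\ell\rfloor^2$ disjoint squares of side $\ell$ in $\Lambda_L$. We denote the corresponding translates of $\zeta_\ell$ by $\zeta_j$.

\emph{Step 1: upper bound.} Take $\ell=\eps^{-3}$ and $b=\ell^{1/5}$. Let $K_*$ be the inverse Fourier transform of $\sqrt{c_\lambda}$ on $\R^2$. In each variable, $\sqrt{c_\lambda}$ extends analytically to $|\operatorname{Im}p|\le\sqrt m/2$, where it is bounded by $Ce^{-\lambda|\operatorname{Re}p|^2/4}$. Shifting the contour gives
\[
|\nabla^nK_*(x)|\le\lambda^{-C}e^{-c|x|}\qquad(n\le6).
\]
Let $K=(1-\lambda)\vartheta(\cdot/b)K_*$, where $\vartheta$ is smooth, radial, supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. Then
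\[
|\hat K-(1-\lambda)\sqrt{c_\lambda}|\le\lambda^5(1+|p|)^{-6}.
\]
Hence $\hat K$ is admissible, and $\hat K^2\le c_0$.

Since $\widetilde U\ge-M$,
\[
\int_\Lambda\widetilde U\ge\sum_j\int\zeta_j^4\widetilde U-M\int_\Lambda\Big(1-\sum_j\zeta_j^4\Big).
\]
The $j$-th term of the sum depends only on the noise in the $j$-th square, so the terms are independent. On the support of $\zeta_j$, the field has the law of the field on $\R^2$ with covariance $\hat K^2$. By \eqref{eq:cond} and Lemma~\ref{lem:tail},
\[
\E\,e^{-\int\zeta_j^4\widetilde U}\le e^{\ell^2\mathsf p_\ell(g)}+C\ell^2\lambda^{-1}e^{M\ell^2-c\eps^{-10}/\sigma}\le2e^{\ell^2\mathsf p_\ell(g)},
\]
because $M\ell^2=\sigma^2\eps^{-8}$. Also $Mb/\ell=\sigma^2\eps^{2/5}\to0$. Proposition~\ref{prop:upper} therefore gives
\begin{equation}\label{eq:Pup}
\overline P_\lambda\le\mathsf p_{\eps^{-3}}(g)+o(1).
\end{equation}

\emph{Step 2: lower bound for the field.} Now fix a large $\ell$ and $\tau\in(0,1)$, and take $L=\lambda^{-2}$. Equip $H^1$ with the norm $\langle w,hw\rangle^{1/2}$. The $\zeta_j$ have disjoint supports, so the map
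\[
\bigoplus_jH^1(\R^2)\to H^1(\Lambda),\qquad(w_j)\mapsto\sum_j\zeta_jw_j
\]
has norm at most $1+C_2/b$. Put $\omega=\omega_\ell=(1+C_2/b)^{-2}$.

Let $\varphi^j$ be independent copies of $\varphi_\tau$ on $\R^2$, and let $\psi=\omega\sum_j\zeta_j\varphi^j$. By duality, the covariance of $\psi$ is at most $\omega h^{-1}$. For small $\lambda$, the field $\psi_\lambda=e^{\lambda\Delta}\psi$ thus has covariance at most $\omega e^{-2\lambda|p|^2}c_0\le c_\lambda$.

Let $W=\frac g2\int\wick{\psi}$ and $W_\lambda=\frac g2\int\wick{\psi_\lambda}$, and let $\nu$ be the tilt of the underlying Gaussian law by $e^{-W}$. By \eqref{eq:cond} and Jensen's inequality,
\[
\log z_\lambda\ge\log\E e^{-W_\lambda}\ge\log\E e^{-W}-\E_\nu[W_\lambda-W].
\]
Under $\nu$ the $\varphi^j$ are still independent, each with density at most $C_{\ell,\tau}$. So $\psi(x)$ and $\nabla\psi(x)$ are bounded in $L^4$, uniformly in $x$ and $L$, under both laws. It follows that $\psi_\lambda(x)-\psi(x)$ is $O(\sqrt\lambda)$ in $L^4$ under both laws. Hence
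\[
|\E_\nu[W_\lambda-W]|\le C_{\ell,\tau}\sqrt\lambda\,|\Lambda|.
\]
The expectation $\E e^{-W}$ factorises over $j$. Let $\lambda\to0$, and then let $\tau\to0$ using Lemma~\ref{lem:nelson}. We obtain
\begin{equation}\label{eq:zlow}
\liminf_{\lambda\to0}L^{-2}\log z_\lambda\ge\mathsf p_\ell(g\omega_\ell^4),\qquad L=\lambda^{-2}.
\end{equation}

\emph{Step 3: lower bound for the gas.} Keep $L=\lambda^{-2}$. Choose a real function $\phi\in C^1_c(\R^2)$ supported in a square of side $L+2\lambda^{-1/4}$, with
\[
\sum_{y\in L\mathbb Z^2}\phi(x+y)^2=1,\qquad\sum_{y\in L\mathbb Z^2}|\nabla\phi(x+y)|^2\le C\lambda^{1/2}.
\]
The map $\Psi\mapsto\phi^{\otimes n}\Psi$ is an isometry from periodic wave functions to Dirichlet wave functions on that square. It increases the kinetic energy by at most $C\lambda^{1/2}n$. It does not increase the potential energy, since $v$ is bounded by its periodisation.

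By the min-max principle, the Dirichlet partition function at $\mu$ is at least the partition function $Z_L(\mu-C\lambda^{1/2})$ on $\Lambda_L$. Fill a large torus $\Lambda_{L'}$ with such squares at mutual distance $1$. They do not interact, so
\[
\liminf_{L'\to\infty}\frac{\log Z_{L'}(\mu)}{L'^2}\ge\frac{\log Z_L(\mu-C\lambda^{1/2})}{(L+2\lambda^{-1/4}+1)^2}.
\]
The denominator is $L^2(1+O(\lambda^{7/4}))$, and the ideal gas term is $O(1/\lambda)$ per unit area. Apply Proposition~\ref{prop:lower}, with $|\kappa|\le C\lambda^{1/2}$, and then \eqref{eq:zlow}. For every large $\ell$ this gives
\begin{equation}\label{eq:Plow}
\liminf_{\lambda\to0}\underline P_\lambda\ge\mathsf p_\ell(g\omega_\ell^4).
\end{equation}

\emph{Step 4: conclusion.} Imposing Neumann conditions on the edges of the unit grid increases the covariance $h^{-1}$ and makes the unit squares independent. By \eqref{eq:cond} and Lemma~\ref{lem:nelson}, $\sup_\ell\mathsf p_\ell(g)<\infty$ for every $g$. The functions $\mathsf p_\ell$ are nonnegative and convex in $g$, hence locally Lipschitz uniformly in $\ell$.

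Since $\omega_\ell\to1$, \eqref{eq:Plow} and \eqref{eq:Pup} applied to hard discs give
\[
\limsup_{\ell\to\infty}\mathsf p_\ell(g)\le\liminf_{\lambda\to0}\underline P_\lambda\le\liminf_{\ell\to\infty}\mathsf p_\ell(g).
\]
Thus $\mathsf p(g,m)$ exists. For general $v$, the same two inequalities show that $\underline P_\lambda$ and $\overline P_\lambda$ converge to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Measure lengths in units of $\sqrt{\beta/\gamma}$. The inverse temperature becomes $\lambda=\gamma$. The new scattering length $a'$ satisfies
\[
\log\frac1{a'}=\frac{4\pi}{\gamma}+\frac12\log\frac1\gamma,
\]
and the new range is exponentially small in $1/\gamma$. Hence Assumption~\ref{ass} holds with $g=1$.

The new chemical potential is $\beta\mu/\gamma=2\sigma_\infty-m+O(\gamma)$. Theorem~\ref{thm:pressure} gives
\[
\beta^2p=\frac{\Li_2(e^{-\gamma m})}{4\pi}+\gamma\big(\sigma_\infty^2+\mathsf p(1,m)+o(1)\big).
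\]
The expansion follows from $\sigma_\infty=-\frac1{4\pi}\log(\gamma m)+O(\gamma)$ and
\[
\Li_2(e^{-x})=\frac{\pi^2}{6}+x(\log x-1)+O(x^2).
\]
Finally, $p$ is convex in $\mu$, so $\Pi$ is a pointwise limit of convex functions. Their one-sided derivatives converge wherever $\Pi'$ exists. This gives the formula for $\rho$.
\end{proof}

\appendix
\section{Estimates for the scattering problem and for Gaussian fields}
The minimiser $f$ in \eqref{eq:scat} is radial, and $0\le f\le1$. Outside the range of $v$ it equals $\log(|x|/a)/\log(R/a)$. It is subharmonic, as one sees by testing with $(f-s\phi)_+$ for $\phi\ge0$. Hence $|x|f'(|x|)$ is nondecreasing. It is nonnegative because $f\in H^1$, so
\begin{equation}\label{eq:f}
0\le f'(|x|)\le\frac{e(R)}{2\pi|x|}.
\end{equation}
The next lemma is a variant of the Dyson lemma of \cite{LSS}.

\begin{lemma}\label{lem:ball}
Let $2\lambda^{1/2+\eta}\le R\le1$ and $\sqrt\lambda\le\tau\le1$. For $\psi\in H^1(B_R)$ and Lipschitz $\phi$,
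\[
\frac{g\lambda}{2}\fint_{B_R}|\psi|^2\le(1+C\tau)\int_{B_R}\Big(|\nabla(\psi-\phi)|^2+\frac12v|\psi|^2\Big)+\frac{C\lambda R^2}{\tau}\sup_{B_R}|\nabla\phi|^2.
\]
\end{lemma}

\begin{proof}
Let $E$ be the integral on the right, which we may assume finite. Put $e=e(R)$, $G=R\sup_{B_R}|\nabla\phi|$ and $\bar\psi=\fint_{\partial B_R}\psi$.

The angular average of $\psi-\bar\psi f$ vanishes on $\partial B_R$, so the Euler--Lagrange equation gives
\[
\int_{B_R}\nabla\psi\cdot\nabla f+\frac12v\psi f=e\bar\psi.
\]
By \eqref{eq:f}, $|\int\nabla\phi\cdot\nabla f|\le eG$. The Cauchy--Schwarz inequality then gives $e|\bar\psi|\le\sqrt{eE}+eG$. The two-dimensional Poincar\'e and trace inequalities give
\[
\Big(\fint_{B_R}|\psi-\bar\psi|^2\Big)^{1/2}\le C\|\nabla\psi\|_{L^2(B_R)}\le C(\sqrt E+G).
\]
Therefore
\[
\Big(e\fint_{B_R}|\psi|^2\Big)^{1/2}\le(1+C\sqrt e)\sqrt E+C\sqrt e\,G.
\]
Square this inequality and use \eqref{eq:e}.
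\end{proof}

We next recall the conditioning inequality \cite{GRS}. Suppose that the covariance of a Gaussian field $\varphi$ is at most that of $\varphi'$. Then $\varphi'$ can be realised as $\varphi$ plus an independent field. With each field Wick ordered by its own covariance, $\E[\wick{\varphi'}\mid\varphi]=\wick{\varphi}$. Jensen's inequality gives
\begin{equation}\label{eq:cond}
\E\,e^{-\int f\wick{\varphi}}\le\E\,e^{-\int f\wick{\varphi'}}.
\end{equation}
The following lemma is Nelson's theorem \cite{Nelson}, for the cutoff used here.

\begin{lemma}\label{lem:nelson}
Work on $\R^2$, on a fixed torus, or on the unit square with Neumann conditions. Couple the fields $\varphi_\lambda$, $0\le\lambda\le1$, so that they have independent increments as $\lambda$ decreases. Let $0\le f\le1$ be supported in a fixed bounded set. Then $V_\lambda=\frac g2\int f\wick{\varphi_\lambda}$ has an $L^2$ limit $V_0$. For every $n<\infty$, uniformly in $f$ and $\lambda$,
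\[
\|e^{-V_\lambda}\|_{L^n}\le C_n,\qquad\|e^{-V_\lambda}-e^{-V_0}\|_{L^n}\le C_n\lambda^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $G_\lambda$ be the covariance kernel. Since $0\le c_0-c_\lambda\le\min(\lambda,c_0)$, we have $\|G_0-G_\lambda\|_2\le C\lambda^{1/2}$. The Hausdorff--Young inequality gives $\|G_\lambda\|_6\le C$. In the Neumann case these bounds follow by reflection.

The family $V_\lambda$ is a martingale with
\[
\E V_\lambda^2=g^2\iint f(x)f(y)G_\lambda(x,y)^4\,dx\,dy.
\]
Hence $V_0$ exists and $\|V_0-V_\lambda\|_{L^2}\le C\lambda^{1/4}$. Hypercontractivity in the fourth Wiener chaos gives $\|V_0-V_\lambda\|_{L^n}\le Cn^2\lambda^{1/4}$ for $n\ge2$.

By \eqref{eq:U}, $V_\lambda\ge-C\log^2(2/\lambda)$. Optimising Chebyshev's inequality over $n$, we get
\[
\mathbb P\big(V_0\le-1-C\log^2(2/\lambda)\big)\le Ce^{-c\lambda^{-1/8}}.
\]
So $e^{-V_0}$ has all moments. By \eqref{eq:cond}, so does $e^{-V_\lambda}$, uniformly in $\lambda$. The last claim follows from H\"older's inequality and $|e^{-x}-e^{-y}|\le|x-y|(e^{-x}+e^{-y})$.
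\end{proof}

\begin{lemma}\label{lem:tail}
Let $\varphi=\hat K(-i\nabla)\xi$ with $\hat K$ admissible. For every square $S$ of side $\ell\ge1$ and every $y>0$,
\[
\mathbb P\Big(\sup_S\big(|\varphi|+\sqrt\lambda|\nabla\varphi|\big)>y\Big)\le C\ell^2\lambda^{-1}e^{-cy^2/\sigma}.
\]
\end{lemma}

\begin{proof}
Let $S'$ be a square of side $\sqrt\lambda$. By \eqref{eq:sob},
\[
\sup_{S'}\big(|\varphi|+\sqrt\lambda|\nabla\varphi|\big)^2\le C\sum_{j=0}^3\fint_{S'}\lambda^j|\nabla^j\varphi|^2.
\]
By \eqref{eq:adm}, each $\lambda^{j/2}\nabla^j\varphi(x)$ is Gaussian with variance at most $C\sigma$. By Jensen's inequality, the exponential of $c/\sigma$ times the right side has expectation at most $2$. Markov's inequality and a union bound over $C\ell^2/\lambda$ such squares finish the proof.
\end{proof}

\end{document}
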